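\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}

\begin{document}

\title[An exact congruence subgroup property]{An exact form of the congruence
subgroup property for $\Aut F_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
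By Asada's theorem, every finite index subgroup of $\Out F_2=GL_2(\Z)$ contains
the stabilizer of an epimorphism, taken up to conjugacy, from $F_2$ onto a finite
group. We prove that every finite index subgroup is \emph{equal} to such a
stabilizer, and that the finite group can be chosen simple, of the form
$PSL_d(\F_p)$. Consequently, every finite index subgroup of $SL_2(\Z)$ is the
Veech group of a normal origami, and every modular curve is a component of a
moduli space of elliptic curves with nonabelian level structure.
\end{abstract}

\maketitle

\section{Introduction}\label{S:I}

Let $F=F_2$ be the free group on $x$ and $y$, and let $\Gamma=\Aut F$. We write
$\Gamma_H$ for the stabilizer in $\Gamma$ of a subgroup $H\subset F$. A normal
subgroup $K\subset F$ of finite index defines the congruence subgroup
$$
\Gamma[K]=\Ker\bigl(\Gamma_K\to\Aut(F/K)\bigr).
$$
Asada \cite{As} proved that $\widehat{\Out F}\to\Out\widehat F$ is injective.
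Bux, Ershov and Rapinchuk \cite{BER} gave a group-theoretic proof and deduced that
\emph{every finite index subgroup of $\Gamma$ contains $\Gamma[K]$ for some
characteristic subgroup $K$ of finite index}. We will call the latter statement
Asada's theorem as well. It says that congruence subgroups can be arbitrarily
small, but it does not answer the following question:

\medskip
\noindent\hskip5mm{\it Which finite index subgroups of $\Out F$ are equal to the
image of some $\Gamma[K]$?}\hfill $(*)$
\medskip

\noindent We show that all of them are, even if $F/K$ is required to be simple.

\begin{mainthm}
Let $\Delta$ be any finite index subgroup of $\Out F\simeq GL_2(\Z)$. There are
arbitrarily large integers $d$ with the following property. For every $p$ in a set
of primes of positive density, $F$ has a normal subgroup $K$ such that
$F/K\simeq PSL_d(\F_p)$ and the images of $\Gamma[K]$ and of $\Gamma_K$ in $\Out F$
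are both equal to $\Delta$.
\end{mainthm}

The two equalities have geometric interpretations, which are recalled in
\S\ref{S:T}.

\begin{maincor}
For every finite index subgroup $\Delta\subset SL_2(\Z)$ there are infinitely many
finite simple groups $G$ such that

{\rm (i)} $\Delta$ is the Veech group of a normal origami with deck group $G$;

{\rm (ii)} the modular curve of $\Delta$ is a connected component of the complex
moduli space of elliptic curves with $G$-structure.
\end{maincor}

One cannot hope that every finite index subgroup of $\Gamma$ itself has the form
$\Gamma[K]$, because $\Gamma[K]\cap\Int F$ is always normal in $\Int F$. We will
see, however, that every finite index subgroup of $\Gamma$ has the form $\Gamma_H$
(Theorem \ref{T:Stab}).

The closest earlier result is the refinement of Asada's theorem due to Ellenberg
and McReynolds (\cite{EM}, Theorem 1.2). They realized $\Delta$ as the Veech group
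of an origami, not required to be normal, provided that $\Delta$ contains $-1$ and
lies in the principal congruence subgroup of level two in $SL_2(\Z)$. Whether all
finite index subgroups of $SL_2(\Z)$ are Veech groups was asked by Schmith\"usen
(cf.\ \cite{EM}) and is recorded as open in \cite{SW}. Regarding (ii), Chen
\cite{Ch} deduced from Asada's theorem that every modular curve is a
\emph{quotient} of a component, for some finite group $G$. Chen, Lubotzky and Tiep
\cite{CLT} found characteristic quotients of $F$ of the form $PSL_3(\F_q)$ and
$PSU_3(\F_q)$, which is the case $\Gamma_K=\Gamma$. (We understand that L.~Hanany
has constructed characteristic simple quotients of unbounded rank, and we claim no
novelty for this particular consequence of the Main Theorem.)

Asada's theorem is an ingredient of our proof, and enters only in Lemma
\ref{L:Mark}. The argument is specific to rank two, and it does not settle the
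congruence subgroup problem for $\Aut F_n$, $n\geqslant3$. Nor do we estimate $d$
or $p$; for bounds in the original containment statement see \cite{BER}, \S5, and
\cite{BL}.

The paper is organized as follows. In \S\ref{S:F} we collect some facts about
representations of $F$. In \S\ref{S:S} we construct a representation with finite
image and prescribed stabilizer. For this we mark the punctures of a covering
surface, an idea taken from \cite{DDH} and \cite{EM}. In \S\ref{S:R} we reduce the
Main Theorem to the construction of a similar representation with Zariski dense
image; strong approximation is used there as in \cite{FL} and \cite{CLT}. The main
task is to pass from a finite image to a dense one without changing the stabilizer.
The tool for this, an explicit convolution of representations, is described in
\S\ref{S:C} and applied in \S\ref{S:P}. The Corollary is derived in \S\ref{S:T}.

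\section{Facts about representations of $F$}\label{S:F}

We identify $F$ with $\Int F\subset\Gamma$ and set $c=xyx^{-1}y^{-1}$. By theorems
of Nielsen (cf.\ \cite{MKS}, 3.5), $\Gamma/F=GL_2(\Z)$, and every $\gamma\in\Gamma$
takes $c$ to a conjugate of $c^{\pm1}$. All representations are complex and
finite-dimensional. For a representation $V$ of $F$, we denote its dual by $V^*$
and set
$$
V^\gamma=V\circ\gamma,\qquad \delta(V)=\rk(V(c)-1).
$$
Then $\delta(V^\gamma)=\delta(V^*)=\delta(V)$.

A representation of $F$ is also a module over the free associative algebra
$\mathcal A=\C\la x,y\ra$, with the same submodules and homomorphisms. Let
$\kappa=xy-yx\in\mathcal A$, and consider the nonunital algebra
$J=\kappa\mathcal A$. We call a $J$-module \emph{trivial} if $J$ acts by zero. To a
representation $V$ we attach the $J$-module
$$
\Phi(V)=\kappa V.
$$
Since $\kappa$ acts as $(c-1)yx$, this is the image of $V(c)-1$, and it has
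dimension $\delta(V)$. Finally, we introduce the formal power series
$$
\Theta(s,t)=1+st\,\kappa(1-sx)^{-1}(1-ty)^{-1}
=1+\sum_{i,j\geqslant0}\kappa x^iy^j\,s^{i+1}t^{j+1}.
$$

\begin{lemma}\label{L:J}
{\rm (i)} If $V$ is irreducible and $\dim V>1$, then $\Phi(V)\neq0$ and
$J\to\End\Phi(V)$ is surjective. Two such representations are isomorphic as soon as
the associated $J$-modules have the same character.

{\rm (ii)} For any representation $U$ of $F$, the nontrivial composition factors of
the $J$-module $U$ are the $\Phi(V)$, where $V$ runs through the composition factors
of $U$ of dimension $>1$, counted with multiplicity.

{\rm (iii)} The algebra $J$ is generated by the coefficients $\kappa x^iy^j$ of
$\Theta-1$, and also by the coefficients of $\log\Theta$.
\end{lemma}

\begin{proof}
(i): By Burnside's theorem, $\mathcal A$ maps onto $\End V$. Hence $\kappa V\neq0$,
and $J$ maps onto $\mathrm{Hom}(V,\kappa V)$. If $V'\not\simeq V$ is irreducible,
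then $\mathcal A$ maps onto $\End V\times\End V'$. So some element of $J$ acts as
$1$ on $\Phi(V)$ and as $0$ on $\Phi(V')$.

(ii): This follows from (i), because $V/\Phi(V)$ is a trivial $J$-module, and
$\Phi(V)=0$ if $\dim V=1$.

(iii): Using $yx=xy-\kappa$, we write a monomial $w$ as
$x^iy^j-\sum w_1\kappa w_2$, where the monomials $w_1,w_2$ are shorter than $w$.
Then $\kappa w=\kappa x^iy^j-\sum(\kappa w_1)(\kappa w_2)$, and the first assertion
follows by induction. The second follows from $\Theta=\exp\log\Theta$.
\end{proof}

We will need one particular representation. It is the adjoint of a specialization
of the Burau representation of the braid group $B_4$, restricted to $F\subset B_4$.
The invariance properties of this restriction were studied in \cite{CLT}. We choose
coordinates in which they can be checked by hand.

\begin{lemma}\label{L:W}
There is an irreducible $8$-dimensional representation $W$ of $F$, defined over
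$\Q$, with the following properties.

{\rm (i)} $W^*\simeq W$, and $W^\gamma\simeq W$ for all $\gamma\in\Gamma$.

{\rm (ii)} Both $W(x)$ and $W(y)$ have eigenvalues
$4,2,2,1,1,\frac12,\frac12,\frac14$. Their spectral projectors $e$ and $f$ for the
eigenvalue $4$ satisfy $\tr(ef)=4$.

{\rm (iii)} $W(c)$ is diagonalizable, with eigenvalues $1,64,\frac1{64}$ of
multiplicities $4,2,2$. In particular, $\delta(W)=4$.
\end{lemma}

\begin{proof}
Define $F\to SL_3(\Q)$ by $x\mapsto a$, $y\mapsto b$, where
$$
a=\begin{pmatrix}2&0&0\\0&1&0\\0&0&\frac12\end{pmatrix},\qquad
b=\frac12\begin{pmatrix}0&0&2\\-15&7&0\\-7&3&0\end{pmatrix},
$$
and let $W$ be the resulting representation on $\mathfrak{sl}_3$. It is self-dual.
The matrices
$$
g_1=\begin{pmatrix}2&0&0\\0&1&0\\0&0&1\end{pmatrix},\quad
g_2=\begin{pmatrix}1&-1&2\\5&-3&5\\2&-1&1\end{pmatrix},\quad
g_3=\begin{pmatrix}0&0&1\\0&-5&0\\1&0&0\end{pmatrix}
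$$
satisfy
$$
g_1(a,b)g_1^{-1}=(a,ba^{-1}),\quad g_2(a,b)g_2^{-1}=(b,a^{-1}),\quad
g_3(a^T,b^T)g_3^{-1}=(a^{-1},b).
$$
A representation and its dual have isomorphic adjoints. So the class of $W$ is fixed
by the automorphisms taking $(x,y)$ to $(x,yx^{-1})$, $(y,x^{-1})$ and $(x,y^{-1})$.
Their images generate $GL_2(\Z)$, which proves (i).

The eigenvalues in (ii) are clear. Let $p_1,p_2,p_3$ be the coordinate projectors on
$\C^3$, and let $p_i'=g_2p_ig_2^{-1}$. Then $e(Z)=p_1Zp_3$ and $f(Z)=p_1'Zp_3'$, so
$\tr(ef)=\tr(p_1p_1')\tr(p_3p_3')=(-2)^2$.

The matrix $ab-4ba$ has rank one. Hence $aba^{-1}b^{-1}$ is conjugate to
$\diag(4,4,\frac1{16})$, which gives (iii).

It remains to prove irreducibility. The Zariski closure of $\la a,b\ra$ is generated
by two tori, so it is connected. It is irreducible on $\C^3$, since $b$ preserves no
proper nonzero coordinate subspace. It is therefore $SL_3$ or a conjugate of $SO_3$,
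and the eigenvalues of the commutator exclude the latter.
\end{proof}

\section{Stabilizers of finite index subgroups}\label{S:S}

Let $M$ be the Mathieu group $M_{11}$. We use the following facts from \cite{At}.
The group $M$ is simple and $2$-generated, and $\Out M=1$. It has elements of orders
$2,3,4,5,11$, and those of order $5$ are all conjugate. It has an irreducible
representation $\tau$ of degree $16$ which is not self-dual.

\begin{lemma}\label{L:Mark}
For every finite index subgroup $\Lambda_0\subset\Gamma$ there are a characteristic
subgroup $L\subset F$ of finite index and a normal subgroup $N\subset L$ such that
$L/N\simeq M$ and $\Gamma_N\subset\Lambda_0$. Moreover, some power of $c$ lies in
$L$ and has order $5$ in $L/N$.
\end{lemma}

\begin{proof}
By Asada's theorem, $\Gamma[K_0]\subset\Lambda_0$ for a characteristic subgroup
$K_0$ of finite index. Let $n$ be a large multiple of $[F:K_0]$, and set
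$$
R=F^3[F,F],\qquad L=K_0\cap R^n[R,R].
$$
We regard $F$ as the fundamental group of a once punctured torus, with $c$ a loop
around the puncture. Then $R$ corresponds to a torus with nine punctures, and loops
around any two of them form part of a basis of $R/[R,R]$. Hence $c$ has order $n$ in
$F/L$, and
\begin{equation}\label{E:cusp}
g^{-1}c^kg\in L\la c\ra\ \text{ with }g\in\{x,y\}
\quad\Longrightarrow\quad n\mid k .
\end{equation}

The punctures of the covering surface attached to $L$ correspond to the cosets
$gL\la c\ra$, the loop around such a puncture being $L$-conjugate to $gc^ng^{-1}$.
The genus of this surface is $1+\frac12[F:L](1-\frac1n)$, which tends to infinity
with $n$. Since $M$ is perfect, for large $n$ there is an epimorphism $L\to M$ with
arbitrarily prescribed values on the puncture loops in a standard presentation of
$L$. Indeed, we can send one handle to a generating pair and use the other handles
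to satisfy the relation. The punctures with $g=1,x,x^2,y,y^2$ are distinct, because
$L\la c\ra\subset R$. We send their loops to elements of orders $5,2,3,4,11$,
respectively, and all other puncture loops to $1$. Let $N$ be the kernel.

Let $\gamma\in\Gamma_N$, and write $\gamma(c)=hc^{\pm1}h^{-1}$. Since $\gamma$
preserves orders in $L/N$, we have $h\in L\la c\ra$, and we may take $h\in L$. As
$L\subset\Gamma_N\cap\Gamma[K_0]$, we may replace $\gamma$ by $h^{-1}\gamma$ and
assume that $\gamma(c)=c^{\pm1}$. Comparing orders again, we find that
$\gamma(g)\in gL\la c\ra$ for $g=x,x^2,y,y^2$. Write $\gamma(x)\equiv xc^k$ modulo
$L$. Then $xc^kxc^k\in x^2L\la c\ra$, so $x^{-1}c^kx\in L\la c\ra$, and $n\mid k$ by
(\ref{E:cusp}). Thus $\gamma(x)\equiv x$ modulo $L$. In the same way
$\gamma(y)\equiv y$, and therefore $\gamma\in\Gamma[K_0]$.
\end{proof}

\begin{thm}\label{T:Stab}
Every finite index subgroup $\Lambda\subset\Gamma$ equals $\Gamma_H$ for some finite
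index subgroup $H\subset F$.
\end{thm}

\begin{proof}
Apply Lemma \ref{L:Mark} to any finite index subgroup $\Lambda_0\subset\Lambda$. Let
$N=N_1,\dots,N_r$ be the $\Lambda$-orbit of $N$, and set $H=\bigcap N_i$. Clearly
$\Lambda\subset\Gamma_H$. Since $M$ is nonabelian and simple, $L/H\simeq M^r$, and
the $N_i$ are the only maximal normal subgroups of $L$ containing $H$. So $\Gamma_H$
permutes them, whence $\Gamma_H\subset\Lambda\Gamma_N=\Lambda$.
\end{proof}

Call a representation $V$ of $F$ \emph{admissible} if it is irreducible, has finite
image, and $V(c)$ has at least two distinct eigenvalues different from $1$. In that
case $\delta(V)\geqslant2$, and $V^*$ and all $V^\gamma$ are admissible as well.

\begin{prop}\label{P:V}
Let $\Lambda\subset\Gamma$ be a finite index subgroup containing $F$. There are
admissible representations $V$, with $\delta(V)$ arbitrarily large, such that
$V^\gamma\simeq V$ if and only if $\gamma\in\Lambda$, and $V^\gamma\not\simeq V^*$
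for all $\gamma\in\Gamma$.
\end{prop}

\begin{proof}
We keep the notation of the preceding proof. The number
$r\geqslant[\Lambda:\Lambda_0]$ can be made arbitrarily large. Since $\Out M=1$, we
have $\Aut(L/H)=M\wr S_r$, and this group acts on $\tau^{\otimes r}$. Thus
$\tau^{\otimes r}$ becomes a representation of $\Lambda$. Let $V$ be its restriction
to $F$. Then $V^\gamma\simeq V$ for $\gamma\in\Lambda$.

The restriction of $V$ to $L$ is the outer tensor power of $\tau$. It is
irreducible, has kernel $H$, and is not self-dual. So $V$ is irreducible and
$V\not\simeq V^*$. If $V^\gamma$ is isomorphic to $V$ or $V^*$, then $\gamma$
preserves $L\cap\Ker V=H$, so $\gamma\in\Lambda$. This proves the assertions about
$V^\gamma$.

Finally, some power of $c$ acts as $\tau(m_1)\otimes\dots\otimes\tau(m_r)$ with
$m_1$ of order $5$. As $m_1$ is conjugate to its nontrivial powers, all four
primitive fifth roots of unity are eigenvalues of $\tau(m_1)$. Hence $V(c)$ has at
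least four distinct eigenvalues, and $\delta(V)\geqslant3\cdot16^{r-1}$.
\end{proof}

\section{A reduction}\label{S:R}

From now on, $\Lambda$ is the preimage in $\Gamma$ of the given subgroup $\Delta$.
We say that an irreducible representation $E$ of $F$, defined over $\overline\Q$, is
\emph{adapted} to $\Lambda$ if

\smallskip
(a) $E^\gamma\simeq E$ for all $\gamma\in\Lambda$;

(b) if $E^\gamma$ is isomorphic to $E\otimes\chi$ or $E^*\otimes\chi$ for some
$\chi\colon F\to\C^\times$, then $\gamma\in\Lambda$;

(c) the image of $F$ in $PGL(E)$ is Zariski dense.
\smallskip

We will use the following case of the strong approximation theorem \cite{We}.
\emph{Let $\mathcal O$ be a ring of $S$-integers in a number field. A finitely
generated Zariski dense subgroup of $SL_d(\mathcal O)$ maps onto
$SL_d(\mathcal O/\mathfrak p)$ for all but finitely many primes $\mathfrak p$ whose
residue field is a prime field.}

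\begin{lemma}\label{L:Red}
If there is a representation $E$ of dimension $d\geqslant3$ adapted to $\Lambda$,
then $d$ has the property stated in the Main Theorem.
\end{lemma}

\begin{proof}
By (a) and Schur's lemma, the projectivization of $E$ extends to a homomorphism
$\rho\colon\Lambda\to PGL_d(\overline\Q)$. Consider the function
$\omega(g)=\tr(g)\tr(g^{-1})$ on $PGL_d$. We claim that for every
$\gamma\in\Gamma\setminus\Lambda$ there is $g\in F$ with
\begin{equation}\label{E:trace}
\omega(\rho(\gamma(g)))\neq\omega(\rho(g)).
\end{equation}
Otherwise, the Zariski closure of $\{(\rho(g),\rho(\gamma(g)))\mid g\in F\}$ is a
proper subgroup of $PGL_d\times PGL_d$. By (c) it projects onto both factors, so by
Goursat's lemma it is the graph of an automorphism of $PGL_d$. Such an automorphism
is a conjugation, possibly composed with the inverse transpose. This contradicts (b).

Lift the images under $\rho$ of a finite generating set of $\Lambda$, containing $x$
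and $y$, to $SL_d(\overline\Q)$. The lifts lie in $SL_d(\mathcal O)$ for a ring
$\mathcal O$ of $S$-integers in a number field $k$. Let $p$ be a large prime that
splits completely in $k$; such primes have positive density. Reduction modulo a
prime above $p$ gives a homomorphism
$$
\rho_p\colon\Lambda\to PSL_d(\F_p),
$$
which is surjective on $F$ by (c) and strong approximation. Set
$K=F\cap\Ker\rho_p$. Then $\Lambda\subset\Gamma_K$ and $\Ker\rho_p\subset\Gamma[K]$.
Since $\Lambda=F\cdot\Ker\rho_p$, the image of $\Gamma[K]$ in $\Out F$ contains
$\Delta$.

It remains to show that $\Gamma_K=\Lambda$. Fix representatives $\gamma$ of the
finitely many nontrivial cosets of $\Lambda$, and for each of them an element $g$
satisfying (\ref{E:trace}). For large $p$, these inequalities survive reduction.
Every automorphism of $PSL_d(\F_p)$ is a conjugation by an element of $PGL_d(\F_p)$,
possibly composed with the inverse transpose \cite{St}, so it preserves $\omega$.
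Hence none of our representatives induces an automorphism of $F/K$.
\end{proof}

Thus the Main Theorem is a consequence of the next statement.

\begin{prop}\label{P:Main}
There are representations of arbitrarily large dimension adapted to $\Lambda$.
\end{prop}

\section{Explicit convolution}\label{S:C}

In this section $V$ and $W$ are arbitrary representations of $F$. Consider the
following operators on $V\otimes W$:
$$
A=V(x)\otimes1,\quad B=V(y)\otimes1,\quad C=1\otimes W(x),\quad D=1\otimes W(y),
$$
and set $P=A-C$, $Q=B-D$. Note that $A,B$ commute with $C,D$. We define the
\emph{convolution} $V*W$ to be the representation of $F$ on $(V\otimes W)^{\oplus2}$
given by
\begin{equation}\label{E:conv}
x\mapsto X=\begin{pmatrix}A&0\\Q&C\end{pmatrix},\qquad
y\mapsto Y=\begin{pmatrix}D&P\\0&B\end{pmatrix}.
\end{equation}

\begin{lemma}\label{L:Eq}
We have $(V*W)^\gamma\simeq V^\gamma*W^\gamma$ for all $\gamma\in\Gamma$, and
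$(V*W)^*\simeq W^**V^*$.
\end{lemma}

\begin{proof}
The elements $\gamma$ for which the first assertion holds for all $V,W$ form a
subgroup containing $F$. It contains the automorphism interchanging $x$ and $y$, as
one sees by interchanging the two summands. It also contains $(x,y)\mapsto(x,xy)$,
because $S=\left(\begin{smallmatrix}1&0\\D&A\end{smallmatrix}\right)$ satisfies
$$
SX=\begin{pmatrix}A&0\\AB&AC\end{pmatrix}=\begin{pmatrix}A&0\\AB-CD&C\end{pmatrix}S,
$$
$$
SXY=\begin{pmatrix}AD&AP\\ABD&ABA\end{pmatrix}=\begin{pmatrix}CD&P\\0&AB\end{pmatrix}S.
$$
These two automorphisms generate $\Gamma$ modulo $F$.

Let $V^T$ denote the representation $x\mapsto V(x)^T$, $y\mapsto V(y)^T$.
Conjugating $X^T$ and $Y^T$ by
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, we get
$(V*W)^T\simeq W^T*V^T$. Twisting by $(x,y)\mapsto(x^{-1},y^{-1})$ now gives the
second assertion.
\end{proof}

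\begin{prop}\label{P:Tens}
Let $V$ and $W$ be irreducible of dimension $>1$.

{\rm (i)} There is a unique $J$-module structure on $\Phi(V)\otimes\Phi(W)$ for which
$\Theta$ acts as $\Theta\otimes\Theta$.

{\rm (ii)} The nontrivial composition factors of the $J$-module $V*W$ are those of
$\Phi(V)\otimes\Phi(W)$, together with $\dim V-\delta(V)$ copies of $\Phi(W)$ and
$\dim W-\delta(W)$ copies of $\Phi(V)$.

{\rm (iii)} If $E$ is a composition factor of $V*W$ with
$\Phi(E)\simeq\Phi(V)\otimes\Phi(W)$, then $c$ acts on $\Phi(E)$ as $c\otimes c$.
\end{prop}

\begin{proof}
Set $\kappa_V=AB-BA$ and $\kappa_W=CD-DC$. Consider the row $u=(-Q,\ P)$ and the
column $v=\binom PQ$. Multiplying out, we get
\begin{equation}\label{E:uv}
\begin{gathered}
XY-YX=vu,\qquad uv=\kappa_V+\kappa_W,\\
uX=Cu+(\kappa_V,\ 0),\qquad Yv=vB+\binom{\kappa_W}0.
\end{gathered}
\end{equation}
Let $\kappa r\in J$, where $r\in\mathcal A$, act on $V\otimes W$ as $u\,r(X,Y)\,v$.
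By the first identity, this makes $V\otimes W$ a $J$-module, and
$v\colon V\otimes W\to V*W$ is a homomorphism whose kernel and cokernel are trivial
$J$-modules. So the two modules have the same nontrivial composition factors.

We now compute the action of $\Theta$ on $V\otimes W$. Put
$$
\hat A=(1-sA)^{-1},\quad \hat B=(1-tB)^{-1},\quad \hat C=(1-sC)^{-1},\quad
\hat D=(1-tD)^{-1}.
$$
The last two identities in (\ref{E:uv}) give
$$
u(1-sX)^{-1}=\hat Cu+(s\hat C\kappa_V\hat A,\ 0),\qquad
(1-tY)^{-1}v=v\hat B+\binom{t\hat D\kappa_W\hat B}0.
$$
Since $s\hat A\hat CP=\hat A-\hat C$ and $tQ\hat B\hat D=\hat B-\hat D$, the product
of these two expressions is
$$
\hat C(\kappa_V+\kappa_W)\hat B+\kappa_V(\hat A-\hat C)\hat B
-\hat C(\hat B-\hat D)\kappa_W+st\,\kappa_V\hat A\hat B\hat C\hat D\kappa_W .
$$
After cancellation, we find that $\Theta$ acts as
\begin{equation}\label{E:fact}
(1+st\,\kappa_V\hat A\hat B)\,(1+st\,\hat C\hat D\kappa_W).
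\end{equation}
The first factor operates on $V$. It induces $\Theta$ on $\Phi(V)$ and the identity
on $V/\Phi(V)$. The second factor operates on $W$. It is the identity on
$\Ker\kappa_W$, and the isomorphism $\kappa_W\colon W/\Ker\kappa_W\to\Phi(W)$
carries it to $\Theta$. By Lemma \ref{L:J}(iii), $V\otimes W$ therefore has a
filtration by submodules with four successive quotients: $\Phi(V)\otimes\Phi(W)$, a
sum of $\dim V-\delta(V)$ copies of $\Phi(W)$, a sum of $\dim W-\delta(W)$ copies of
$\Phi(V)$, and a trivial module. This proves (i) and (ii).

For (iii), choose $r\in\mathcal A$ with $r(X,Y)=(YX)^{-1}$. Then $1+\kappa r$ acts
as $c$ on $V*W$, and hence on $\Phi(E)$. Setting $m=A^{-1}B^{-1}D^{-1}CD$, we have
$$
YX=\begin{pmatrix}DA+PQ&PC\\BQ&BC\end{pmatrix},\qquad
(YX)^{-1}v=\binom{B^{-1}-m}{C^{-1}Qm}.
$$
So $1+\kappa r$ acts on $V\otimes W$ as
$$
1-QB^{-1}+AC^{-1}Qm=(ABA^{-1}B^{-1})(C^{-1}D^{-1}CD).
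$$
As $\kappa_W\,C^{-1}D^{-1}CD=CDC^{-1}D^{-1}\kappa_W$, this operator induces
$c\otimes c$ on $\Phi(V)\otimes\Phi(W)$.
\end{proof}

\section{Proof of Proposition \ref{P:Main}}\label{S:P}

In this section, $W$ is the representation from Lemma \ref{L:W}, $V$ is admissible,
and $\delta=\delta(V)$. We first single out a composition factor of $V*W$ which
determines $V$. Then we prove that its image is dense.

\begin{lemma}\label{L:Irr}
The $J$-module $\Phi(V)\otimes\Phi(W)$ is irreducible.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the unital algebra of operators on this module generated by $J$,
and let $\mathcal B_0=\{z\in\End\Phi(W)\mid 1\otimes z\in\mathcal B\}$. Every
coefficient $\ell$ of $\log\Theta$ acts as $\ell\otimes1+1\otimes\ell$, so
$[\ell,\mathcal B_0]\subset\mathcal B_0$.

The terms of $\Theta\otimes\Theta$ linear in $t$ show that $\kappa\varphi(x)$ acts as
$\kappa\varphi(x)\otimes1+1\otimes\kappa\varphi(x)$ for every polynomial $\varphi$.
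Since $4$ is not an eigenvalue of $V(x)$, we can choose $\varphi$ with
$\varphi(V(x))=0$ and $\varphi(W(x))=e$. Thus $\mathcal B_0$ contains the
restriction of $\kappa e$ to $\kappa W$. Let $w$ span the image of $e$. Then
$\kappa w=(x-4)yw\neq0$, for otherwise $\C w$ would be $F$-invariant. So
$\kappa e\neq0$, and dually $e\kappa\neq0$. As $e$ has rank one, it follows that
$\kappa e\kappa\neq0$. Hence $\mathcal B_0$ contains an operator of rank one.

The one-parameter groups $\exp(\C\ell)$ normalize $\mathcal B_0$, and by Lemma
\ref{L:J} they generate an irreducible group of operators on $\Phi(W)$. They
preserve the proper subspace $(\operatorname{rad}\mathcal B_0)\Phi(W)$, so
$\mathcal B_0$ is semisimple. Being connected, they preserve each
$\mathcal B_0$-isotypic component, so there is only one. Its multiplicity is one
because of the operator of rank one. Thus $\mathcal B_0=\End\Phi(W)$. Consequently,
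$\mathcal B$ contains every $\ell\otimes1$, and by Lemma \ref{L:J} it is the full
matrix algebra.
\end{proof}

By Proposition \ref{P:Tens} and Lemma \ref{L:J}, $V*W$ has a composition factor
$E(V)$ with
$$
\Phi(E(V))\simeq\Phi(V)\otimes\Phi(W).
$$
The remaining factors are $\dim V-\delta$ copies of $W$, four copies of $V$, and
possibly some one-dimensional representations. Since
$\delta(E(V))=4\delta>\max(4,\delta)$, the factor $E(V)$ is the unique one on which
$c-1$ has the largest rank. Like $V*W$, it is defined over $\overline\Q$.

\begin{lemma}\label{L:Spec}
Let $E=E(V)$.

{\rm (i)} The limits $\Pi_x=\lim(E(x)/4)^n$ and $\Pi_y=\lim(E(y)/4)^n$ exist. They
are projectors of rank $\delta$, and
\begin{equation}\label{E:proj}
\Pi_x\Pi_y\Pi_x=4\Pi_x,\qquad \Pi_y\Pi_x\Pi_y=4\Pi_y .
\end{equation}

{\rm (ii)} $E(c)$ is diagonalizable. Its eigenvalues are $1$ and the numbers
$64^{\pm1}\zeta$, where $\zeta$ runs through the eigenvalues of $V(c)$ other than $1$.
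\end{lemma}

\begin{proof}
Let $\chi$ be a one-dimensional factor of $V*W$. By Lemmas \ref{L:Eq} and \ref{L:W},
for every $n\in\Z$ the number $\chi(x^ny)$ is an eigenvalue of $V(x^ny)$ or of
$W(y)$. These numbers are therefore bounded, so $|\chi(x)|=1$. By (\ref{E:conv}),
$X$ has $6\dim V$ eigenvalues off the unit circle, counted with multiplicity, and
$\dim V$ of them equal $4$. Removing the copies of $W$, we see that the
corresponding numbers for $E(x)$ are $6\delta$ and $\delta$.

(i): All eigenvalues of $X$ and $Y$ other than $4$ have modulus at most $2$. The
eigenvalue $4$ is semisimple, with spectral projectors
$$
\begin{pmatrix}0&0\\eQ(4-A)^{-1}&e\end{pmatrix}\quad\text{and}\quad
\begin{pmatrix}f&fP(4-B)^{-1}\\0&0\end{pmatrix}.
$$
So the limits exist already on $V*W$, and it suffices to check (\ref{E:proj}) there.
Let $\xi\in V$, and let $w$ span the image of $e$. Applying the second projector and
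then the first, we get
$$
\binom0{\xi\otimes w}\mapsto\binom{(A-4)(4-B)^{-1}(\xi\otimes fw)}0
\mapsto\binom0{\xi\otimes efw}.
$$
Since $efw=\tr(ef)w=4w$, the first identity follows. The second is symmetric. We
have seen that $\rk\Pi_x=\delta$ on $E$, and (\ref{E:proj}) gives
$\rk\Pi_y=\rk\Pi_x$.

(ii): By Proposition \ref{P:Tens}(iii), $c$ is diagonalizable on $\Phi(E)=(c-1)E$,
with eigenvalues $64^{\pm1}\zeta$. None of these is $1$, so
$E=\Phi(E)\oplus\Ker(c-1)$. The second summand is nonzero because
$\dim E\geqslant6\delta>\dim\Phi(E)$.
\end{proof}

\begin{lemma}\label{L:Fun}
{\rm (i)} $E(V)^\gamma\simeq E(V^\gamma)$ for all $\gamma\in\Gamma$, and
$E(V)^*\simeq E(V^*)$.

{\rm (ii)} If $V'$ is admissible and $E(V')\simeq E(V)\otimes\chi$ for some
$\chi\colon F\to\C^\times$, then $V'\simeq V$.
\end{lemma}

\begin{proof}
(i): By Lemmas \ref{L:Eq} and \ref{L:W}, $(V*W)^\gamma\simeq V^\gamma*W$ and
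$(V*W)^*\simeq W*V^*$. By Proposition \ref{P:Tens}(ii), $W*V^*$ and $V^**W$ have the
same composition factors of dimension $>1$. It remains to take the factor on which
$c-1$ has the largest rank.

(ii): On both $E(V)$ and $E(V')$, the only eigenvalue of maximal modulus of $x$ and
of $y$ is $4$. Hence $\chi=1$. The trace of
$\Theta(s_1,t_1)\cdots\Theta(s_n,t_n)$ on $\Phi(E(V))$ is the product of its traces
on $\Phi(V)$ and on $\Phi(W)$, and similarly for $V'$. The trace on $\Phi(W)$ is a
power series with constant term $4$, so it can be cancelled. Comparing coefficients
for all $n$, we conclude that $\Phi(V)$ and $\Phi(V')$ have the same character. Now
apply Lemma \ref{L:J}(i).
\end{proof}

Let $\mathbf G$ be the Zariski closure of the image of $F$ in $GL(E)$, where
$E=E(V)$. Let $\mathbf G^\circ$ be its identity component, and let $\g$ be the
derived algebra of its Lie algebra.

\begin{lemma}\label{L:Simple}
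The Lie algebra $\g$ is simple and acts irreducibly on $E$.
\end{lemma}

\begin{proof}
We write $x,y,c$ for the corresponding operators on $E$. Let $Z$ be the commutant of
$\mathbf G^\circ$ in $\End E$. It is normalized by $F$. Some powers of $x$ and $y$
lie in $\mathbf G^\circ$, so $Z$ commutes with $\Pi_x$ and $\Pi_y$. By
(\ref{E:proj}), the conditions $z\Pi_x=0$ and $z\Pi_y=0$ then define the same
subspace $I\subset Z$. Since $x\Pi_x=\Pi_xx=4\Pi_x$, and similarly for $y$, we have
\begin{equation}\label{E:Z}
xzx^{-1}-z\in I\quad\text{and}\quad yzy^{-1}-z\in I\qquad\text{for all }z\in Z.
\end{equation}
In particular, $F$ normalizes $I$. So the span of $IE$ is a subrepresentation killed
by $\Pi_x\neq0$, and therefore $I=0$. Now (\ref{E:Z}) shows that $Z$ commutes with
$F$, so $Z=\C$. The normal subgroup $\mathbf G^\circ$ acts semisimply, and hence
irreducibly.

It follows that $\g$ is semisimple and irreducible. Thus $E=E_1\otimes\dots\otimes
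E_k$, where the factors correspond to the simple ideals of $\g$, and $F$ permutes the
subalgebras $\mathcal E_i=\End E_i$ of $\End E$. Elements of $\mathbf G^\circ$ are
decomposable tensors. Passing to the limit, we get $\Pi_x=\bigotimes p_i$ and
$\Pi_y=\bigotimes q_i$ with projectors $p_i,q_i\in\mathcal E_i$. By (\ref{E:proj}),
$\rk p_i=\rk q_i$. As $\delta>1$, we may assume that $\rk p_1>1$. Then the algebra
$\Pi_x\mathcal E_1\Pi_x$ is noncommutative and commutes with $\Pi_x\mathcal E_j\Pi_x$
for all $j\neq1$, so it is different from each of them. But
$\Pi_xxzx^{-1}\Pi_x=\Pi_xz\Pi_x$ for all $z\in\End E$. Hence $x$ normalizes
$\mathcal E_1$, and in the same way so does $y$. Therefore $F$ acts on
$E=E_1\otimes E'$, where $E'=\bigotimes_{i>1}E_i$, by decomposable tensors.

Suppose that $k>1$, and write $c=c_1\otimes c'$. Both factors are diagonalizable.
Neither is scalar, for otherwise $F$, and with it $\mathbf G$, would have abelian
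image in $PGL(E_1)$ or $PGL(E')$. By Lemma \ref{L:Spec}(ii), the products $\xi\eta$
of an eigenvalue of $c_1$ and an eigenvalue of $c'$ have exactly three moduli,
$\frac1{64},1,64$, and
\begin{equation}\label{E:mod}
|\xi\eta|=1\quad\Longrightarrow\quad\xi\eta=1 .
\end{equation}
If all eigenvalues of one factor had the same modulus, then (\ref{E:mod}) would make
this factor scalar. So each factor has at least two moduli. Since the products have
only three, each factor has exactly two, and the larger modulus of one factor times
the smaller modulus of the other is $1$. By (\ref{E:mod}), each factor then has just
one eigenvalue of the larger modulus. Thus $c$ has just one eigenvalue of modulus
$64$, contrary to the admissibility of $V$. Hence $k=1$.
\end{proof}

\begin{lemma}\label{L:SL}
If $V\not\simeq V^*$, then $\g=\mathfrak{sl}(E)$.
\end{lemma}

\begin{proof}
A nonzero $\g$-invariant bilinear form on $E$ would be unique up to a scalar, giving
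$E^*\simeq E\otimes\chi$ for some $\chi$. Lemma \ref{L:Fun} excludes this, so $E$ is
not self-dual as a $\g$-module. Therefore $\g$ has type $A_n$ $(n\geqslant2)$, $D_n$
($n$ odd) or $E_6$. In each case all roots have the same length, and outer
automorphisms take $E$ to its dual. So $c$ induces an inner automorphism of $\g$ and
lies in the connected reductive group $\C^\times\mathbf G^\circ$. Choose a maximal
torus of this group containing $c$. We write $\la\mu,\alpha\ra$ for the pairing of a
character $\mu$ of the torus with the coroot of $\alpha$. We call
$\log_{64}|\mu(c)|$ the \emph{level} of $\mu$.

The weights of $E$ have levels $-1,0,1$, and all three occur. Every root is a
difference of two weights, so its level is an integer between $-2$ and $2$, and by
irreducibility some root has odd level. Choose simple roots of nonnegative level.
The highest root involves all of them, so if one had level $2$, the others would have
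level $0$, which is impossible. Thus the simple roots have level $0$ or $1$, and
level $1$ occurs. Consider the path in the Dynkin diagram to a given node from a
nearest node of level one. The sums of its initial segments are roots of level one.
Hence \emph{the roots of level one span the space of all roots}.

Every weight of level one is reached from the highest weight through weights of level
one, by subtracting simple roots. These weights take at least two values on $c$, so
two of them differ by a root $\beta$ of level zero with $\beta(c)\neq1$. In
particular, there is a weight $\mu$ of level one with $\la\mu,\beta\ra>0$. Weights of
level zero take the value $1$ on $c$, so no two of them differ by $\beta$, and
therefore they are all orthogonal to $\beta$.

Let $\alpha$ be a root and $\nu$ a weight, both of level one. Then
$\la\nu,\alpha\ra\geqslant0$, since $\nu+\alpha$ is not a weight. If
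$\la\nu,\alpha\ra>0$, then $\nu-\alpha$ is a weight of level zero. Thus
\begin{equation}\label{E:root}
\la\nu,\alpha\ra>0\quad\Longrightarrow\quad\la\nu,\beta\ra=\la\alpha,\beta\ra .
\end{equation}
We apply this to the weights $\mu$ and $\mu-\beta$. If
$\la\alpha,\beta\ra\leqslant0$, then $\la\mu,\alpha\ra=0$. If $\la\alpha,\beta\ra=1$,
then $\la\mu,\alpha\ra=\la\mu-\beta,\alpha\ra+1>0$, so $\la\mu,\beta\ra=1$. In that
case $\la\mu-\beta,\beta\ra=-1$, so (\ref{E:root}) forces
$\la\mu-\beta,\alpha\ra=0$, that is, $\la\mu,\alpha\ra=1$. The second case does
occur, because the roots of level one span and are permuted by the reflection
$s_\beta$. We conclude that $\la\mu,\beta\ra=1$ and that $\mu$, as a weight of $\g$,
is uniquely determined by $\beta$.

The same argument applies to $E^*$ and produces the same weight of $\g$. So if $E$
has a weight $\mu'$ of level $-1$ with $\la\mu',\beta\ra>0$, then
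$-s_\beta\mu'=\mu$ on $\g$. In particular, $\mu$ and $\mu'$ have the same length.
Some extremal weight pairs positively with $\beta$, so $\mu$ is extremal, and so is
$\mu'$ if it exists. But then $\mu$ and $-\mu$ would both be extremal, making $E$
self-dual. So $\mu'$ does not exist.

The Weyl group is transitive on the roots. We have thus shown that for every root
$\alpha$ exactly one weight pairs positively with $\alpha$, that this pairing is $1$,
and that this weight has multiplicity one. In particular, root vectors have rank one.
Suppose that $\nu$, $\nu-\alpha$ and $\nu-\alpha'$ are weights, with $\alpha\neq\alpha'$
roots. Then $\la\nu,\alpha\ra=1$ and $\la\nu-\alpha',\alpha\ra\leqslant0$, so
$\la\alpha',\alpha\ra>0$ and $\alpha-\alpha'$ is a root. By irreducibility, it follows
that any two distinct weights differ by a root. So all weights have multiplicity one,
and in a basis of weight vectors $\g$ contains every off-diagonal matrix unit.
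\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Main}]
Take $V$ as in Proposition \ref{P:V}, and set $E=E(V)$. Conditions (a) and (b) follow
from Lemma \ref{L:Fun}, and (c) follows from Lemma \ref{L:SL}. Finally,
$\dim E\geqslant4\delta(V)$ can be made arbitrarily large.
\end{proof}

\section{Topological interpretation}\label{S:T}

A finite index subgroup $H\subset F$ defines a finite cover of the punctured square
torus, called an \emph{origami}. The origami is \emph{normal} if $H$ is normal, and
then its deck group is $F/H$. By \cite{Sch}, Proposition 1, its Veech group is the
intersection of $SL_2(\Z)$ with the image of $\Gamma_H$ in $\Out F$.

For a finite group $G$, a \emph{$G$-structure} on a complex elliptic curve is an
epimorphism onto $G$, up to conjugacy, from the fundamental group of the curve
punctured at the origin. By \cite{Ch}, the components of the corresponding moduli
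space are indexed by the $SL_2(\Z)$-orbits of conjugacy classes of epimorphisms
$\varphi\colon F\to G$. The component of $\varphi$ is the quotient of the upper half
plane by the stabilizer of its class. This stabilizer is the intersection of
$SL_2(\Z)$ with the image of $\Gamma[\Ker\varphi]$.

\begin{proof}[Proof of the Corollary]
Let $K$ be as in the Main Theorem, and set $G=F/K$. Apply the above descriptions to
$H=K$ and to the canonical epimorphism $\varphi\colon F\to G$.
\end{proof}

We close with the origin of (\ref{E:conv}), which was not needed in the proofs. View
$V$ and $W$ as local systems on an elliptic curve punctured at $0$. Their sheaf
convolution has as its fiber at $z$ a cohomology group of $V(w)\otimes W(z-w)$, with
$w$ ranging over the curve punctured at $0$ and $z$; see \cite{Ka}, \cite{KW}. The
matrices (\ref{E:conv}) were found by moving $z$ around the curve and recording the
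effect on cocycles, in the spirit of the matrix form of Katz's middle convolution
given in \cite{DR}. From this point of view, Lemma \ref{L:Eq} expresses the fact that
$GL_2(\Z)$ respects the group law of the torus, and the factorization (\ref{E:fact})
is an elementary counterpart of the Tannakian formalism of \cite{KW}.

\end{document}
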